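\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The inverse Littlewood--Offord problem for quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a quadratic polynomial in $n$ independent uniform signs which takes some value with probability $\rho\geq n^{-C}$. We show that, after at most $n^{\eps}$ of the variables are fixed,
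\[ Q=c+\sum_t u_tw_t+\sum_s g_sG_s \qquad\text{with}\qquad \prod_s\|G_s\|_2\leq n^{\eps}\rho^{-1}. \]
Here both sums have bounded length, the $u_t$ and $w_t$ are affine, the $u_t$ have integer coefficients of polynomial size, the $g_s$ are scalars, and $G_s$ is an integer quadratic form of standard deviation $\|G_s\|_2$. This proves a conjecture of Costello on the structure of concentrated bilinear forms. It also gives a quadratic version of the optimal inverse Littlewood--Offord theorem, as asked for by Nguyen and Vu, with a bound that is sharp up to the factor $n^{\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be uniform on $\{-1,1\}^n$ and let
\[ Q(x)=\sum_{i<j}a_{ij}x_ix_j+\sum_i b_ix_i+b_0 \]
have complex coefficients. The \emph{concentration probability} of $Q$ is $\rho(Q):=\max_{z}\PP(Q(\xi)=z)$. The inverse Littlewood--Offord problem asks what $Q$ must look like when $\rho(Q)\geq n^{-C}$.

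There are two natural sources of concentration. The first is algebraic. A sum $u_1w_1+\dots+u_mw_m$ of products of affine forms vanishes whenever all the $u_t$ do, regardless of the $w_t$, and this can have polynomially large probability if the $u_t$ have small integer coefficients. The second is arithmetic. For a multilinear quadratic form $G=\sum_{i<j}\gamma_{ij}x_ix_j$, let $\|G\|_2:=(\sum_{i<j}|\gamma_{ij}|^2)^{1/2}$, which is the standard deviation of $G(\xi)$. If $G_1,\dots,G_r$ are non-zero forms of this kind with integer coefficients, and $g_1,\dots,g_r\in\CC$, then Chebyshev's inequality and the pigeonhole principle give
\begin{equation}\label{eq:example}
\rho(g_1G_1+\dots+g_rG_r)\geq c_r\prod_{s=1}^r\|G_s\|_2^{-1}
\end{equation}
for some $c_r>0$.

We prove that there are no other sources, and that the arithmetic part need not be much larger than \eqref{eq:example} suggests.

\begin{theorem}\label{thm:main}
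For $C>0$ and $\eps\in(0,1)$ there is an integer $m$ so that the following holds for all sufficiently large $n$. If $\rho:=\rho(Q)\geq n^{-C}$, then one can assign values $\pm1$ to at most $n^{\eps}$ of the variables so that, as a function of the remaining signs,
\begin{equation}\label{eq:main}
Q=c+\sum_{t=1}^m u_tw_t+\sum_{s=1}^r g_sG_s ,
\end{equation}
where $0\leq r\leq4(C+1)/\eps$, where $c,g_1,\dots,g_r\in\CC$, and where
\begin{enumerate}
\item the $w_t$ are affine forms with complex coefficients;
\item the $u_t$ are affine forms with integer coefficients of absolute value at most $n^m$, and they vanish simultaneously with probability at least $n^{-m}$;
\item the $G_s$ are non-zero multilinear quadratic forms with integer coefficients, and
\begin{equation}\label{eq:size}
\prod_{s=1}^r\|G_s\|_2\leq n^{\eps}\rho^{-1}.
\end{equation}
\end{enumerate}
\end{theorem}

Conversely, a function of the form \eqref{eq:main} takes only $n^{O(1)}$ values on the common zero set of the $u_t$, and so has concentration probability $n^{-O(1)}$. Thus Theorem~\ref{thm:main} characterizes polynomial concentration, up to the exceptional variables. Some exceptions must be allowed, since $\log n$ of the variables can be prescribed at polynomial cost.

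\subsection{Progressions and counting}
Inverse theorems are usually stated in terms of generalized arithmetic progressions. By a \emph{progression} of \emph{rank} $r$ we mean a set
\begin{equation}\label{eq:gap}
P=\{x_1g_1+\dots+x_rg_r: x_s\in\Z,\ |x_s|\leq h_s\},
\end{equation}
where the $h_s$ are positive integers. Its \emph{volume} is $\prod_s(2h_s+1)$.

Costello \cite[Conjecture 1]{Cos} conjectured that if a bilinear form in random signs has concentration probability at least $n^{-C}$, then its matrix is a sum of three parts: a matrix of bounded rank, a matrix with entries in a progression of bounded rank and polynomial volume, and a sparse matrix. A bilinear form is a quadratic polynomial in twice as many variables, so this conjecture follows from the next statement.

\begin{corollary}\label{cor:gap}
Under the hypotheses of Theorem~\ref{thm:main} there is a symmetric matrix $L$ of rank $O_{C,\eps}(1)$ with the following property. For every $k\geq1$ there is a progression $P$ of some rank $r=O_{C,\eps}(1)$ and volume
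\[ O_{C,\eps}\big(n^{\eps}\rho^{-1}k^{-r/2}\big) \]
such that $a_{ij}-L_{ij}\in P$ for all but at most $k+n^{1+\eps}$ pairs $i<j$.
\end{corollary}

For example, with $k=n^2/\log n$ the volume is at most $n^{C-r+2\eps}$, which forces $r\leq C$ when $\eps$ is small. Theorem~\ref{thm:main} also determines the number of concentrated forms on the logarithmic scale.

\begin{corollary}\label{cor:count}
Fix $C>1$. The number of multilinear quadratic forms $Q$ in $n$ variables with coefficients in $\Z\cap[-n^C,n^C]$ and $\rho(Q)\geq n^{-C}$ is
\[ n^{(C-1+o(1))\binom n2}. \]
\end{corollary}

The proof of this corollary shows that $n^{\eps}$ in \eqref{eq:size} cannot be replaced by any negative power of $n$. We do not know whether it can be replaced by a constant, and we have not tried to optimize $m$.

\subsection{History of the inverse problem}
Erd\H{o}s \cite{Erd}, improving on Littlewood and Offord, showed that a linear form with $n$ non-zero coefficients has concentration probability $O(n^{-1/2})$. Hal\'asz \cite{Hal} used Fourier analysis to obtain better bounds in the absence of additive structure. The inverse point of view is due to Tao and Vu \cite{TV09}, and was developed in a different form by Rudelson and Vershynin \cite{RV}. The optimal result for linear forms is the following.

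\begin{theorem}[Nguyen and Vu \cite{NV11}]\label{thm:NV}
Let $C>0$, $\eps\in(0,1)$ and $n^{\eps}\leq k\leq n$. If a complex linear form in $n$ signs has concentration probability $\rho\geq n^{-C}$, then all but at most $k$ of its coefficients lie in a progression of some rank $r=O_{C,\eps}(1)$ and volume $O_{C,\eps}(\rho^{-1}k^{-r/2})$.
\end{theorem}

Apart from the factor $n^{\eps}$, Corollary~\ref{cor:gap} has the same relation between rank, volume and number of exceptions.

The quadratic problem came to prominence through the work of Costello, Tao and Vu \cite{CTV} on random symmetric matrices. After near-optimal bounds by Costello \cite{Cos} and by Meka, Nguyen and Vu \cite{MNV}, the analogue of Erd\H{o}s's bound was proved by Kwan and Sauermann \cite{KS23} in degree two, and recently by Grebennikov \cite{Gre} in every degree.

Most inverse results for quadratics concern probabilities above $1/n$, where the conclusions are purely algebraic. Costello \cite{Cos} proved that a bilinear form with $\rho\geq n^{-1+\eps}$ is close to having rank one. Kwan and Sauermann \cite{KS20}, for bounded coefficients, and then Jin, Kwan, Sauermann and Wang \cite{JKSW} showed that a quadratic polynomial with $\rho\geq n^{-1+\eps}$ is close to having bounded rank. Grebennikov and Kwan \cite{GK} related polynomials of bounded rank to lattice point counting.

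Below $1/n$ the arithmetic examples appear, and the best previous result is that of Nguyen \cite{Ngu}. He showed that if $\rho\geq n^{-C}$ then, for most rows of the matrix $(a_{ij})$, a multiple of the row differs from an integer combination of $O(1)$ fixed rows by a vector whose linear concentration probability is $n^{-O(1)}$. Each reduced row therefore has a progression of its own. Nguyen also found a structure common to the rows, but this structure is not a progression, and the exponents involved are not tied sharply to $C$. Nguyen and Vu \cite[Section 11]{NV13} asked for a single genuine progression with optimal parameters. This problem and Costello's conjecture are raised again in the introduction of \cite{JKSW}.

\subsection{Decoupling on the Fourier side}\label{ss:theme}
The usual way to linearize a quadratic polynomial is to apply Cauchy--Schwarz to the event $Q=z$. This replaces $\rho$ by $\rho^2$ or a higher power, a loss that \eqref{eq:size} does not allow.

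Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} met the same obstacle in proving their sharp bound for the least singular value of a random symmetric matrix. They pass to the characteristic function first and decouple at each frequency separately, so that the loss falls on the integrand. (They credit this step to \cite{KS20}, and point to related arguments of Berkowitz and of Nguyen.) They then use the quasi-randomness of their matrix to show that the integrand is small.

We use this idea in the inverse direction, for an arbitrary matrix. The frequencies at which the characteristic function is at least $\rho/2$ have measure at least $\rho/2$. Decoupling weakens the threshold that defines this set, but does not reduce its measure. The rest of our proof is arranged so that the threshold affects only the constant $m$, while the measure becomes the bound \eqref{eq:size}.

We borrow several other ideas. Level sets and their duals are used as in \cite{Hal,NV11}, and maximal dissociated sets as in \cite{TV09}. An $\ell^2$ form of the linear inverse theorem, in the spirit of \eqref{eq:size}, appears in work of Tao \cite{Tao}. Our main new step, Lemma~\ref{lem:rational}, is modelled on the theorem of Flanders \cite{Fla} on linear spaces of matrices of bounded rank, which also plays a part in comparing notions of rank for trilinear forms; see \cite{Lam}.

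\section{Proof sketch}\label{sec:sketch}

\subsection{A model case}
Let $A=(a_{ij})$ and let $\theta:\CC\to\R/\Z$ be a random additive character. Decoupling gives a set $\Theta$ of characters, of measure at least $\rho/2$, on which
\begin{equation}\label{eq:sketch}
\E\,e^{2\pi i\theta(\la AY,Z\ra)}\geq n^{-O(1)}
\end{equation}
for random vectors $Y,Z$ with disjoint supports. Suppose for a moment that \eqref{eq:sketch} could only hold because $\theta(\la AY,Z\ra)$ is usually near $0$. By Parseval's identity, only $O(1/\rho)$ numbers $g$ have $\theta(g)$ near $0$ for most $\theta\in\Theta$. These numbers form an approximate group. Freiman's theorem would then place $\la AY,Z\ra$ in a progression of volume $O(1/\rho)$ with high probability, and a second moment argument would give \eqref{eq:size}.

\subsection{Low rank and torsion}
The supposition fails in two ways. The first is that $\theta(A)$ may be close to a matrix of low rank. For each $\theta$ we can remove this effect by restricting to the kernel of an integer matrix $K(\theta)$ with boundedly many rows. However, we need the same kernel for all $\theta$, and a pigeonhole argument would lose too much of the measure of $\Theta$.

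We therefore build the kernel greedily. If some $\theta\in\Theta$ is still far from trivial on the current kernel, we add the rows of $K(\theta)$. After $k$ steps the chosen characters form a triangular system, and so give $k$ essentially independent obstructions to the event $\la AY,Z\ra=0$. This event has probability $n^{-O(1)}$, so the process stops after $O(1)$ steps. We then project onto the final kernel, which changes $A$ by a matrix of bounded rank. Since characters take values in $\R/\Z$, the projection must have integer entries.

The second failure is torsion. For instance, $\theta(A)$ could be half of an integer matrix whose rank modulo $2$ is $\log n$. We deal with this by replacing $\theta$ with a small integer multiple, which costs a small power of $n$ in the measure of $\Theta$.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:decouple} contains the decoupling step. We construct $K(\theta)$ in Section~\ref{sec:single}, the common kernel in Section~\ref{sec:common} and the projections in Section~\ref{sec:project}. Torsion is removed in Section~\ref{sec:torsion} and the progression is found in Section~\ref{sec:gap}. In Section~\ref{sec:final} we prove Theorem~\ref{thm:main} and its corollaries.

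\section{Definitions and preliminaries}\label{sec:prelim}

\subsection{Notation and parameters}
Fix $C$, $\eps$ and $Q$ as in Theorem~\ref{thm:main}, and let $A$ be the symmetric matrix with zero diagonal and off-diagonal entries $a_{ij}$. We take $n$ to be large. Constants implicit in $O(\cdot)$ depend only on $C$ and $\eps$. Set
\[ D:=4C+1,\qquad \mu:=\frac{\eps^2}{1000(C+1)},\qquad M:=\lceil n^{\mu}\rceil, \]
\[ q:=M^{-10},\qquad \lambda_1:=M^{-50},\qquad \lambda_2:=M^{-70},\qquad \lambda_3:=M^{-90}. \]

Write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to the nearest integer. The pairing $\la x,y\ra=\sum_ix_iy_i$ is bilinear, and we also use it for $x\in\T^n$ and $y\in\Z^n$. We identify $\R^I$ with the vectors supported on $I\subseteq[n]$. For $\beta\in\T^n$ and an integer matrix $K$ with $d$ rows and $n$ columns, put
\[ \|\beta\|_I:=\Big(\sum_{i\in I}\|\beta_i\|^2\Big)^{1/2},\qquad \dist_I(\beta,K):=\min_{\alpha\in\T^d}\|\beta-K^T\alpha\|_I . \]
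We call $K$ \emph{admissible} if $0\leq d=O(1)$ and its entries lie in $\{0,\dots,n\}$. A \emph{Euclidean seminorm} $|\cdot|_*$ on $\R^I$ is the square root of a positive semidefinite quadratic form. Its \emph{trace} is $\sum_{i\in I}|e_i|_*^2$, where the $e_i$ are the standard basis vectors.

\subsection{Frequencies}
A \emph{frequency} is a homomorphism $\theta$ from the discrete group $(\CC,+)$ to $\T$. We apply frequencies to vectors and matrices entrywise. They form a compact group, and we write $|\Theta|$ for the Haar probability measure of a set $\Theta$ of frequencies. If $\theta$ is Haar distributed then $\E_\theta\,e(\theta(g))=\mathbf 1\{g=0\}$. For a positive integer $t$, the map $\theta\mapsto t\theta$ is an automorphism, so it preserves measure. Consequently,
\begin{equation}\label{eq:multiples}
\text{if each $\theta\in\Theta$ has $t\theta\in\Theta'$ for some $1\leq t\leq T$, then } |\Theta'|\geq|\Theta|/T.
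\end{equation}

\subsection{Random vectors}
For $I\subseteq[n]$ and $\lambda\in(0,1]$, write $Y\sim\cL_\lambda(I)$ if $Y\in\Z^I$ has independent coordinates, equal to $1$ and to $-1$ with probability $\lambda/4$ each, and to $0$ otherwise. For $\beta\in\T^n$ we have $\E\,e(\la\beta,Y\ra)=\prod_{i\in I}(1-\lambda\sin^2\pi\beta_i)$, and therefore
\begin{equation}\label{eq:cf}
\max\{0,\,1-10\lambda\|\beta\|_I^2\}\leq\E\,e(\la\beta,Y\ra)\leq\exp(-\lambda\|\beta\|_I^2).
\end{equation}
If $|\cdot|_*$ is a Euclidean seminorm of trace $T$, then orthogonality of the coordinates gives
\begin{equation}\label{eq:second}
\E\,\|\la\beta,Y\ra\|^2\leq\lambda\|\beta\|_I^2\qquad\text{and}\qquad\E\,|Y|_*^2\leq\lambda T .
\end{equation}

Given an integer matrix $K$, sample $Y\sim\cL_{\lambda_1}(I)$, and then sample $Y'$ from $\cL_{\lambda_1}(I)$ conditioned on $KY'=KY$. We write $\cK(I,K)$ for the law of $y=Y-Y'$. This vector is symmetric and satisfies $Ky=0$. Both $Y$ and $Y'$ have law $\cL_{\lambda_1}(I)$, so \eqref{eq:second} holds for $y$ with $4\lambda_1$ in place of $\lambda$.

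A \emph{$q$-random} set contains each index independently with probability $q$. In the \emph{random pair} $(I,J)$, each index of $[n]$ is independently placed in $I$ with probability $q$, in $J$ with probability $q$, and in neither otherwise. Random vectors attached to a random pair are taken to be independent given $(I,J)$.

\subsection{Progressions}
We write $jX$ for the $j$-fold sumset of $X$. The progression \eqref{eq:gap} is \emph{$j$-proper} if the sums $\sum_sx_sg_s$ with $|x_s|\leq jh_s$ are distinct. In that case each $g\in jP$ has well-defined coordinates $x_s(g)$. We use the Freiman--Ruzsa theorem in the following form. See \cite{Ruz} and \cite[Chapter 5]{TVbook}, and see \cite{TVJohn} for the passage to a $16$-proper progression.

\begin{theorem}\label{thm:FR}
Let $X$ be a finite subset of a torsion-free abelian group with $0\in X=-X$ and $|2X|\leq\Lambda|X|$. Then
\begin{enumerate}
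\item $4X$ contains a $1$-proper progression of rank $O_\Lambda(1)$ and volume $\Omega_\Lambda(|X|)$;
\item $X$ is contained in a $16$-proper progression of rank $O_\Lambda(1)$ and volume $O_\Lambda(|X|)$.
\end{enumerate}
\end{theorem}

\section{Decoupling and the large frequencies}\label{sec:decouple}

Let $\Theta$ be the set of frequencies $\theta$ such that
\[ \E\,e(\theta(\la AY,Z\ra))\geq n^{-D} \]
for all disjoint $I,J\subseteq[n]$, where $Y\sim\cL_1(I)$ and $Z\sim\cL_1(J)$ are independent. Our starting point is that $\Theta$ is large. The proof is the decoupling argument of \cite[Section 5]{CJMS}, without the exponential tilt.

\begin{lemma}\label{lem:decouple}
We have $|\Theta|\geq\rho/2$. Moreover, $\PP(\la AY,Z\ra=0)\geq n^{-D}$ for all $I,J,Y,Z$ as above.
\end{lemma}

\begin{proof}
Let $\varphi(\theta):=\E\,e(\theta(Q(\xi)))$, so that $\rho\leq\E_\theta|\varphi(\theta)|$. Apply Jensen's inequality in the variables outside $I$, and expand the square using a second copy $\xi_I'$ of $\xi_I$. The difference $\xi_I-\xi_I'$ is distributed as $2Y$, and the phase is now affine in the variables outside $I$. Hence
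\[ |\varphi(\theta)|^2\leq\E_Y\prod_{j\notin I}\big|\cos\big(4\pi\theta((AY)_j)\big)\big|. \]
Discarding the factors with $j\notin J$ and squaring again gives
\[ |\varphi(\theta)|^4\leq\E_Y\prod_{j\in J}\cos^2\big(4\pi\theta((AY)_j)\big)=\E\,e(4\theta(\la AY,Z\ra)). \]
Thus $4\theta\in\Theta$ whenever $|\varphi(\theta)|\geq\rho/2$, which holds on a set of measure at least $\rho/2$. Averaging the last display over $\theta$ gives $\PP(\la AY,Z\ra=0)\geq\rho^4$.
\end{proof}

The next lemma transfers such lower bounds from $Y$ to any distribution on a suitable ellipsoid.

\begin{lemma}\label{lem:ellipsoid}
Let $\gamma\in\T^n$ be random and independent of $Y\sim\cL_\lambda(I)$, and suppose that $\E\,e(\la\gamma,Y\ra)\geq\delta>0$. Then there is a Euclidean seminorm $|\cdot|_*$ on $\R^I$, of trace at most $100\lambda^{-1}\log(2/\delta)$, with the following property. If $y,y'$ are i.i.d.\ integer points of its unit ball, independent of $\gamma$, then
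\[ \E\,e(\la\gamma,y-y'\ra)\geq\delta/8 . \]
\end{lemma}

\begin{proof}
Regard $\gamma$ as a point of $[-1/2,1/2)^n$. By \eqref{eq:cf}, the event $\cG:=\{\lambda\|\gamma\|_I^2\leq\log(2/\delta)\}$ has probability at least $\delta/2$. Define $|x|_*^2:=100\,\E[\la\gamma,x\ra^2\mid\cG]$, which has the required trace. If $|x|_*\leq1$ then $\E[\cos2\pi\la\gamma,x\ra\mid\cG]\geq1-2\pi^2/100\geq1/2$. So, by Cauchy--Schwarz,
\[ \E\,e(\la\gamma,y-y'\ra)=\E_\gamma\big|\E_y\,e(\la\gamma,y\ra)\big|^2\geq\PP(\cG)/4.\qedhere \]
\end{proof}

\begin{corollary}\label{cor:separated}
Let $H\in\T^{n\times n}$, and let $Y\sim\cL_\lambda(I)$ and $Z\sim\cL_\lambda(J)$ be independent. Suppose that $\E\,e(\la HY,Z\ra)\geq\delta\geq n^{-D}$. Then there is a Euclidean seminorm on $\R^I$, of trace $O(\lambda^{-1}\log n)$, with the following property. If $X$ is a set of integer points of its unit ball, and
\[ \|H(y-y')\|_J\geq\lambda^{-1/2}\log n\qquad\text{for all distinct }y,y'\in X, \]
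then $|X|\leq16/\delta$.
\end{corollary}

\begin{proof}
We may assume that $X$ is finite and non-empty. Apply Lemma~\ref{lem:ellipsoid} with $\gamma=H^TZ$, and take $y,y'$ uniform on $X$. By \eqref{eq:cf} we get $\delta/8\leq|X|^{-1}+\exp(-\log^2n)$.
\end{proof}

\section{The structure of a single frequency}\label{sec:single}

In this section we show that for each $\theta\in\Theta$, a small multiple of the random vector $\theta(AZ)$ usually lies near a fixed torus of bounded dimension.

\begin{lemma}\label{lem:single}
Let $\kappa,\nu\in(0,1)$ depend only on $C$ and $\eps$, and put $N:=M^{\nu}$. For each $\theta\in\Theta$ there is an admissible matrix $K(\theta)$ with the following property. If $J$ is $q$-random and $Z\sim\cL_{\lambda_1}(J)$, then with probability at least $1-\kappa$ there is an integer $1\leq\tau\leq N$ such that
\[ \dist_{J^c}\big(\tau\theta(AZ),K(\theta)\big)\leq N . \]
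\end{lemma}

\begin{proof}
Put $H:=\theta(A)$, $\ell:=\lceil1/\mu\rceil$ and $N_0:=\lfloor N^{1/(2\ell)}\rfloor$. Choose a constant $d_0$ with $N_0^{d_0}>16n^D$, and let $d:=\lceil4\ell d_0/\kappa\rceil$. Let $(J_0,Z_0):=(J,Z)$, let $(J_a,Z_a)_{1\leq a\leq d}$ be further independent copies, and put $I:=J_0\cup\dots\cup J_d$. A \emph{relation} is a non-zero integer vector $(x_0,\dots,x_d)$ with $|x_a|<N_0$ for all $a$ and
\[ \Big\|\sum_ax_aHZ_a\Big\|_{I^c}<\log n . \]
We first claim that
\begin{equation}\label{eq:relation}
\PP(\text{no relation has }x_0\neq0)\leq d_0/d+o(1).
\end{equation}

Condition on the sets $J_a$. Since $\theta\in\Theta$, Corollary~\ref{cor:separated} applies to the sets $I,I^c$ with $\lambda=1$ and $\delta=n^{-D}$. Let $|\cdot|_*$ be the resulting seminorm. By \eqref{eq:second} we have $\E|Z_a|_*^2=O(\lambda_1\log n)$. So, with probability $1-o(1)$, we have $|Z_a|_*\leq((d+1)N_0)^{-1}$ for all $a$. Suppose that this holds, and let $S\subseteq\{0,\dots,d\}$ be a maximal set which supports no relation. The $N_0^{|S|}$ vectors $\sum_{a\in S}x_aZ_a$ with $0\leq x_a<N_0$ lie in the unit ball and are separated as in the corollary. Hence $|S|<d_0$. By maximality, every $a\notin S$ lies in the support of a relation. The indices $a$ are exchangeable, so \eqref{eq:relation} follows.

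A relation says nothing about the coordinates in $J_1\cup\dots\cup J_d$, so we repeat the construction. Keeping the same $(J,Z)$, take $\ell$ independent families $(J_{l,a},Z_{l,a})_{1\leq a\leq d}$, for $l\in[\ell]$, and put $W_l:=\bigcup_aJ_{l,a}$. With probability at least $1-\kappa/2$, every family has a relation with $x_0\neq0$. Also $\PP(\bigcap_lW_l\neq\emptyset)\leq n(dq)^{\ell}=o(1)$. We may therefore fix the families so that $\bigcap_lW_l=\emptyset$, and so that all $\ell$ relations exist with probability at least $1-\kappa$ over $(J,Z)$.

Partition $[n]$ into sets $V_l$ with $V_l\cap W_l=\emptyset$. For each $l$ and $a$, choose $k_{l,a}\in\{0,\dots,n\}^{V_l}$ with $\|HZ_{l,a}-k_{l,a}/n\|_{V_l}\leq1$. Let $K(\theta)$ have these $\ell d$ vectors as its rows.

Suppose that all $\ell$ relations exist, and let $\tau\leq N_0^{\ell}$ be the product of their values of $|x_0|$. Rescale each relation so that $x_0=\tau$. All coefficients are then at most $N_0^\ell$ in absolute value. Using the $l$th relation on $V_l\setminus J$, we obtain
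\[ \dist_{J^c}(\tau HZ,K(\theta))\leq\ell N_0^{\ell}(\log n+d)\leq N.\qedhere \]
\end{proof}

\section{A common kernel for all frequencies}\label{sec:common}

Given a matrix $K$, let $(I,J)$ be a random pair, let $y\sim\cK(I,K)$ and $z\sim\cK(J,K)$, and define the random complex number
\[ X_K:=\la Ay,z\ra . \]
It is symmetric, so its Fourier coefficients are real. The aim of this section is the following lemma, which raises the threshold from $n^{-D}$ to $M^{-4}$ at little cost in measure.

\begin{lemma}\label{lem:common}
There is an admissible $K$ for which the set $\Theta_1:=\{\theta:\E\,e(\theta(X_K))\geq M^{-4}\}$ satisfies $|\Theta_1|\geq M^{-7}\rho/2$.
\end{lemma}

Call $\omega\in\T$ \emph{almost rational} if $\|t\omega\|\leq M^{-10}$ for some integer $1\leq t\leq M^3$. We will deduce Lemma~\ref{lem:common} from the next statement, in which $K$ does not depend on $\theta$.

\begin{lemma}\label{lem:rational}
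There is an admissible $K$ such that, for every $\theta\in\Theta$, the point $\theta(X_K)$ is almost rational with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $k:=\lceil10D/\mu\rceil$, and apply Lemma~\ref{lem:single} with $\kappa=1/(100k^3)$ and $N=M^{1/(4k^2)}$. Suppose that the conclusion fails for every matrix obtained by stacking fewer than $k$ of the matrices $K(\theta)$. Then we can choose $\theta_1,\dots,\theta_k\in\Theta$ in turn so that $\theta_a$ violates the conclusion for the matrix $K_a$ obtained by stacking $K(\theta_1),\dots,K(\theta_{a-1})$.

Take one random pair $(I,J)$, and vectors $y_a\sim\cK(I,K_a)$ and $z_a\sim\cK(J,K_a)$ for $a\in[k]$. Put $g_{bc}:=\la Ay_b,z_c\ra$. Let $\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_k$ be independent of these and of each other, each distributed as the difference of two independent uniform elements of $[M]$. We show that the array $(g_{bc})$ has the following three properties with positive probability.
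\begin{enumerate}
\item[(i)] For at least $k/4$ indices $a$, the point $\theta_a(g_{aa})$ is not almost rational.
\item[(ii)] Whenever $\max\{b,c\}>a$, there is an integer $1\leq\tau\leq N^2$ with $\|\tau\theta_a(g_{bc})\|\leq M^{-20}$.
\item[(iii)] $\PP_{\alpha,\beta}\big(\sum_{b,c}\alpha_b\beta_cg_{bc}=0\big)\geq n^{-D}/64$.
\end{enumerate}

\smallskip\noindent\emph{Property} (i). The expected number of such indices is at least $k/2$, so (i) has probability at least $1/3$.

\smallskip\noindent\emph{Property} (ii). By symmetry we may suppose that $b>a$. Write $z_c=Z-Z'$, where $Z$ and $Z'$ each have law $\cL_{\lambda_1}(J)$, and apply Lemma~\ref{lem:single} to both. With probability at least $1-2\kappa$, there are $1\leq\tau\leq N^2$ and $\zeta\in\T^n$, determined by $(J,Z,Z')$, such that $\|\zeta\|_{J^c}\leq2N^2$ and $\tau\theta_a(Az_c)-\zeta$ lies in the image of $K(\theta_a)^T$. As $b>a$, we have $K(\theta_a)y_b=0$, and so $\tau\theta_a(g_{bc})=\la\zeta,y_b\ra$. Since $I\subseteq J^c$, it follows from \eqref{eq:second} that
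\[ \E\big[\|\la\zeta,y_b\ra\|^2\mid I,J,Z,Z'\big]\leq16\lambda_1N^4=o(M^{-40}). \]
Markov's inequality and a union bound over $a,b,c$ show that (ii) fails with probability at most $1/50+o(1)$.

\smallskip\noindent\emph{Property} (iii). Condition on $(I,J)$. Let $\theta$ be Haar distributed and let $Z\sim\cL_1(J)$, independently of everything else. By Lemma~\ref{lem:decouple}, we may apply Lemma~\ref{lem:ellipsoid} on $I$ with $\gamma=\theta(AZ)$, $\lambda=1$ and $\delta=n^{-D}$. The seminorm has trace $O(\log n)$. So \eqref{eq:second} shows that, with probability $1-o(1)$, we have $|y_b|_*\leq1/(kM)$ for all $b$. In that case every combination of the $y_b$ with coefficients in $[M]$ lies in the unit ball, and the lemma gives
\[ \PP_{\alpha,Z}\Big(\Big\la A\sum_b\alpha_by_b,\,Z\Big\ra=0\Big)\geq n^{-D}/8 . \]
Now condition on such vectors $y_b$, which does not change the law of the $z_c$. Repeating the argument on $J$, with $\gamma=\theta(A\sum_b\alpha_by_b)$, shows that (iii) has probability $1-o(1)$.

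\smallskip
Fix an array satisfying (i), (ii) and (iii). For each $a$, let $\tau_a\leq N^{2k^2}=M^{1/2}$ be the product over $b,c$ of the integers given by (ii). Then $\|\tau_a\theta_a(g_{bc})\|\leq M^{-19}$ whenever $\max\{b,c\}>a$. So the event in (iii) implies that, for every $a$,
\begin{equation}\label{eq:triangular}
\Big\|\sum_{b,c\leq a}\alpha_b\beta_c\,\tau_a\theta_a(g_{bc})\Big\|\leq k^2M^{-17}\leq M^{-10}/4 .
\end{equation}

Let $a$ be one of the indices in (i), and condition on $\alpha_b,\beta_b$ for all $b<a$. The pairs $(\alpha_a,\beta_a)$ satisfying \eqref{eq:triangular} form a bipartite graph with fewer than $2M$ vertices on each side. Suppose that it has a $4$-cycle, with vertices $x,x'$ on one side and $v,v'$ on the other. Taking the alternating sum around the cycle gives
\[ \|(x-x')(v-v')\tau_a\theta_a(g_{aa})\|\leq M^{-10}. \]
Since $4M^2\tau_a\leq M^3$, this makes $\theta_a(g_{aa})$ almost rational, which it is not. So there is no $4$-cycle, and by the K\H{o}v\'ari--S\'os--Tur\'an theorem the graph has $O(M^{3/2})$ edges. Each edge has probability at most $M^{-2}$. Hence \eqref{eq:triangular} has conditional probability $O(M^{-1/2})$.

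Exposing the pairs $(\alpha_a,\beta_a)$ in order, we find that the event in (iii) has probability $O(M^{-k/8})=O(n^{-5D/4})$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:common}]
Take $K$ from Lemma~\ref{lem:rational} and let $\theta\in\Theta$. For some $1\leq t\leq M^3$ we have $\PP(\|t\theta(X_K)\|\leq M^{-10})\geq M^{-3}/2$. Let $T:=20M^3$. The Fej\'er kernel $\sum_{|s|<T}(1-|s|/T)e(sx)$ is non-negative, and is at least $T/2$ when $\|x\|\leq M^{-10}$. Therefore
\[ \sum_{|s|<T}(1-|s|/T)\,\E\,e(st\theta(X_K))\geq5 . \]
The term $s=0$ equals $1$, so $\E\,e(st\theta(X_K))\geq4/T\geq M^{-4}$ for some $1\leq s<T$. Thus $st\theta\in\Theta_1$ with $st\leq M^7$. The lemma follows from \eqref{eq:multiples} and Lemma~\ref{lem:decouple}.
\end{proof}

\section{Subtracting the algebraic part}\label{sec:project}

From now on $K$ is the matrix given by Lemma~\ref{lem:common}, and $d=O(1)$ is its number of rows. We now trade the conditioning on $K$ for a change in the matrix $A$.

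\begin{lemma}\label{lem:subtract}
There is a complex $n\times n$ matrix $B$ with the following properties.
\begin{enumerate}
\item $\la(A-B)x,x\ra$ is a sum of $O(1)$ products $u_t(x)w_t(x)$ of linear forms, where the $u_t$ have integer coefficients of absolute value at most $M$.
\item Let $(I,J)$ be a random pair, $Y\sim\cL_{\lambda_2}(I)$ and $Z\sim\cL_{\lambda_2}(J)$. Then the set
\[ \Theta_2:=\{\theta:\E\,e(\theta(\la BY,Z\ra))\geq M^{-5}\} \]
satisfies $|\Theta_2|\geq M^{-12}\rho/2$.
\end{enumerate}
\end{lemma}

In this section we put $N:=M^{1/8}$. The following fact supplies integer projections onto the kernel of $K$.

\begin{fact}\label{fact:generators}
For every $V\subseteq[n]$ there are $O(1)$ vectors $v_t\in\Z^V$ with $\|v_t\|_1\leq N$ such that, for each $i\in V$, the vector $Ke_i$ is an integer combination of the $Kv_t$ with coefficients of absolute value at most $N$.
\end{fact}

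\begin{proof}
Let $X:=\{0\}\cup\{\pm Ke_i:i\in V\}\subseteq\Z^d$. For $j\leq n$ we have $|jX|\leq(3n^2)^d$. By the pigeonhole principle, there is a power of five $j\leq N/5$ with $|5jX|=O(|jX|)$. By Theorem~\ref{thm:FR}(1), the set $4jX$ contains a $1$-proper progression $P$, as in \eqref{eq:gap}, with rank $O(1)$ and $|P|=\Omega(|jX|)$. Let $X_0\subseteq X$ be maximal such that the translates $x+P$, $x\in X_0$, are disjoint. These translates lie in $5jX$, so $|X_0|=O(1)$. By maximality, $X\subseteq X_0+2P$.

Put $b:=\lfloor N/2\rfloor$. Consider the elements of $X_0$, together with the elements $b^ag_s\in P$ for which $a\geq0$ and $b^a\leq h_s$. There are $O(1)$ of these, since $h_s\leq|P|=n^{O(1)}$. Each lies in $4jX$, and so equals $Kv$ for some $v\in\Z^V$ with $\|v\|_1\leq N$. Expanding coordinates in base $b$ writes every element of $X_0+2P$ as a combination of them, with coefficients of absolute value at most $2b\leq N$.
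\end{proof}

Call a matrix \emph{simple} if it equals $\mathrm{Id}-\sum_tv_tu_t^T$, where the sum has $O(1)$ terms, $u_t,v_t\in\Z^n$ and $\|u_t\|_\infty\leq M$. The next lemma will be applied once to each side of the bilinear form.

\begin{lemma}\label{lem:replace}
Let $(I,J)$ be a random pair, $y\sim\cK(I,K)$ and $Y\sim\cL_{\lambda_2}(I)$. Let $\beta\in\T^n$ be a random vector which is independent of $(I,y,Y)$ given $J$. If $\E\,e(\la\beta,y\ra)\geq\delta\geq M^{-5}$, then there is a deterministic simple matrix $\Pi$ with
\[ \E\,e(\la\beta,\Pi Y\ra)\geq\delta/8 . \]
\end{lemma}

\begin{proof}
Let $\cG$ be the event that $\E[e(\la\beta,y\ra)\mid\beta,J]\geq\delta/2$, so that $\PP(\cG)\geq\delta/2$. We first show that
\begin{equation}\label{eq:near}
\dist_{J^c}(\beta,K)\leq M^{31}\qquad\text{on }\cG.
\end{equation}
Fix $\beta$, $I$ and $J$, let $Y_1\sim\cL_{\lambda_1}(I)$, and put $f(v):=\E[e(\la\beta,Y_1\ra)\mathbf 1\{KY_1=v\}]$. There are at most $(3n^2)^d$ possible values of $KY_1$. Summing over these,
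\[ \E_y\,e(\la\beta,y\ra)=\sum_v\frac{|f(v)|^2}{\PP(KY_1=v)}\leq\sum_v|f(v)|\leq(3n^2)^d\int_{\T^d}\E\,e(\la\beta-K^T\alpha,Y_1\ra)\,d\alpha . \]
The last step uses Fourier inversion and the non-negativity in \eqref{eq:cf}. Given $J$, the set $I$ is a $q/(1-q)$-random subset of $J^c$. After averaging over $I$, the vector $Y_1$ therefore has law $\cL_{q\lambda_1/(1-q)}(J^c)$. So on $\cG$ we get from \eqref{eq:cf} that
\[ \delta/2\leq(3n^2)^d\exp\big(-q\lambda_1\dist_{J^c}(\beta,K)^2\big), \]
which implies \eqref{eq:near}.

On $\cG$, choose $\alpha$ attaining the distance in \eqref{eq:near}. Let $\zeta$ equal $\beta-K^T\alpha$ on $J^c$ and vanish on $J$. Define weights $\omega_i:=\E[\|\zeta_i\|^2\mid\cG]+1/n$. They lie in $[1/n,2]$ and have sum at most $2M^{62}$. Partition $[n]$ into $O(1)$ classes, so that two weights in the same class differ by a factor of at most $N$.

Apply Fact~\ref{fact:generators} to each class. For each $i$, let $\Pi e_i$ be $e_i$ minus the combination of the vectors $v_t$ of its class given by that fact. Then $\Pi$ is simple and $K\Pi=0$. Moreover, $\Pi e_i$ is supported in the class of $i$, and $\|\Pi e_i\|_1\leq N^3$. By Minkowski's inequality,
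\begin{equation}\label{eq:weights}
\E\Big[\sum_i\|\la\zeta,\Pi e_i\ra\|^2\,\Big|\,\cG\Big]\leq N^7\sum_i\omega_i\leq M^{63}.
\end{equation}

Let $W$ be the union of the supports of all the $v_t$. Then $|W|\leq M$, so $\PP(J\cap W\neq\emptyset)\leq qM=o(\delta)$. If $\cG$ holds, $J\cap W=\emptyset$ and $i\notin J$, then the support of $\Pi e_i$ avoids $J$, and so
\[ (\Pi^T\beta)_i=\la\beta-K^T\alpha,\Pi e_i\ra=\la\zeta,\Pi e_i\ra . \]
By \eqref{eq:weights} and Markov's inequality, we conclude that $\|\Pi^T\beta\|_{J^c}\leq M^{32}$ with probability at least $\delta/4$. By \eqref{eq:cf}, the conditional expectation of $e(\la\Pi^T\beta,Y\ra)$ given $(\beta,I,J)$ is at least $1/2$ on this event, and is always non-negative.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subtract}]
Let $\theta$ be uniform on $\Theta_1$ and independent of everything else, so that $\E\,e(\theta(\la Ay,z\ra))\geq M^{-4}$. Lemma~\ref{lem:replace} with $\beta=\theta(Az)$ gives a simple $\Pi$ with
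\[ \E\,e(\theta(\la A\Pi Y,z\ra))\geq M^{-4}/8. \]
Apply it again with $\beta=\theta(A\Pi Y)$, exchanging the roles of $I$ and $J$. This gives a simple $\Pi'$ such that $B:=\Pi'^TA\Pi$ satisfies
\[ \E\,e(\theta(\la BY,Z\ra))\geq M^{-4}/64 . \]
Hence $|\Theta_2|\geq(M^{-4}/64-M^{-5})|\Theta_1|\geq M^{-5}|\Theta_1|$, which proves (2). Part (1) follows from the definition of a simple matrix and the identity
\[ \la(A-B)x,x\ra=\la Ax,(\mathrm{Id}-\Pi')x\ra+\la A(\mathrm{Id}-\Pi)x,\Pi'x\ra.\qedhere \]
\end{proof}

\section{Removing torsion}\label{sec:torsion}

Fix $B$ as in Lemma~\ref{lem:subtract}. For a random pair $(I,J)$, with $Y\sim\cL_{\lambda_3}(I)$ and $Z\sim\cL_{\lambda_3}(J)$, define
\[ X_B:=\la BY,Z\ra . \]
We can now reach the model case of Section~\ref{sec:sketch}.

\begin{lemma}\label{lem:torsion}
The set $\Theta_3:=\{\theta:\E\,\|\theta(X_B)\|^2\leq M^{-4}\}$ satisfies $|\Theta_3|\geq M^{-18}\rho/2$.
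\end{lemma}

The main tool is an approximate form of Lagrange's theorem. Its proof adapts the matching argument from the classical construction of Haar measure by Hall's theorem.

\begin{fact}\label{fact:lagrange}
Let $\psi$ be a symmetric, subadditive function on an abelian group with $\psi(0)=0$, and let $R>0$. Call a set \emph{separated} if $\psi(x-x')\geq R$ for all distinct $x,x'$ in it. Let $\cB$ be a set containing $0$, let $T$ be a positive integer, and suppose that every separated subset of $T\cB$ has at most $T$ elements. Then there is an integer $1\leq\tau\leq T$ such that $\psi(\tau y)\leq TR$ for all $y\in\cB$.
\end{fact}

\begin{proof}
Let $f(j)$ be the largest size of a separated subset of $j\cB$. Then $1=f(0)\leq f(1)\leq\dots\leq f(T)\leq T$, so $f(j)=f(j+1)$ for some $j<T$. Let $X\subseteq j\cB$ be separated of size $\tau:=f(j)$, and let $y\in\cB$. Form a bipartite graph between $X+y$ and $X$ by joining points at distance less than $R$.

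If some $U\subseteq X+y$ had fewer than $|U|$ neighbours in $X$, then replacing those neighbours by $U$ would give a separated subset of $(j+1)\cB$ larger than $X$. So Hall's theorem gives a permutation $\pi$ of $X$ with $\psi(x+y-\pi(x))<R$ for all $x$. Summing over $x\in X$ gives $\psi(\tau y)\leq\tau R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:torsion}]
Let $\theta\in\Theta_2$ and $H:=\theta(B)$. With probability at least $M^{-5}/2$, the pair $(I,J)$ satisfies the hypothesis of Corollary~\ref{cor:separated} with $\lambda=\lambda_2$ and $\delta=M^{-5}/2$. Fix such a pair, and let $|\cdot|_*$ be the resulting seminorm, which has trace $O(M^{70}\log n)$. The corollary allows us to apply Fact~\ref{fact:lagrange} in $\Z^I$ with
\[ \psi(y)=\|Hy\|_J,\qquad R=M^{35}\log n,\qquad T=M^6,\qquad\cB=\{y\in\Z^I:|y|_*\leq M^{-6}\}. \]
We obtain $1\leq\tau\leq M^6$ such that $\|\tau Hy\|_J\leq M^{41}\log n$ for all $y\in\cB$. For $Y\sim\cL_{\lambda_3}(I)$, we have $\PP(Y\notin\cB)=O(M^{-8}\log n)$ by \eqref{eq:second}. Applying \eqref{eq:second} also to $Z$ gives
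\[ \E\big[\|\tau\theta(X_B)\|^2\mid I,J\big]\leq\PP(Y\notin\cB)+\lambda_3M^{82}\log^2n\leq M^{-5}. \]
By the pigeonhole principle, one value of $\tau$ works for a set $\cG$ of pairs $(I,J)$ with $\PP(\cG)\geq M^{-12}$. Thus $\E[\|\tau\theta(X_B)\|^2\mid\cG]\leq M^{-5}$.

It remains to remove the conditioning. We may generate $(Y,Z)$ by taking an independent $\lambda_3$-random set $S$, and then sampling from $\cL_1(I\cap S)$ and $\cL_1(J\cap S)$. The law of $(I,J)$ is a product measure over the indices. Conditioning on $\cG$ gives a measure with relative entropy $\log(1/\PP(\cG))\leq12\log M$. Expand this by the chain rule as a sum of $n$ non-negative terms. By convexity, the relative entropy of the marginal on a fixed set $S$ is at most the sum of the terms indexed by $S$; this is Shearer's inequality. Its average over $S$ is therefore at most $12\lambda_3\log M$.

By Pinsker's inequality, conditioning on $\cG$ changes the law of $(Y,Z)$ by at most $(6\lambda_3\log M)^{1/2}\leq M^{-5}$ in total variation. Hence $\tau\theta\in\Theta_3$, and the lemma follows from \eqref{eq:multiples} and Lemma~\ref{lem:subtract}.
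\end{proof}

\section{Finding the progression}\label{sec:gap}

In this section we prove that, away from a few indices, the off-diagonal entries of $B$ lie in one progression and have small coordinates in $\ell^2$.

\begin{lemma}\label{lem:entries}
There is a $16$-proper progression $P$ as in \eqref{eq:gap}, of rank $O(1)$ and volume at most $M^{19}/\rho$, and a set $S$ of $O(M^{200})$ indices, such that $4B_{ij}\in16P$ for all distinct $i,j\notin S$, and
\[ \sum_{\substack{i,j\notin S\\ i\neq j}}x_s(4B_{ij})^2=O(M^{200}h_s^2)\qquad\text{for every }s. \]
\end{lemma}

We begin with the values of the bilinear form. This is where the measure of $\Theta_3$ is used.

\begin{lemma}\label{lem:values}
There is a $16$-proper progression $P$, of rank $O(1)$ and volume at most $M^{19}/\rho$, with $\PP(X_B\notin P)\leq M^{-2}$.
\end{lemma}

\begin{proof}
For $g\in\CC$ let $\psi(g):=(\E\|\theta(g)\|^2)^{1/2}$, where $\theta$ is uniform on $\Theta_3$. This function is symmetric and subadditive. Put $U(t):=\{g:\psi(g)\leq t\}$. If $g\in U(1/10)$ then $|\int_{\Theta_3}e(\theta(g))\,d\theta|\geq|\Theta_3|/2$. So Parseval's identity gives
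\[ |U(1/10)|\leq4/|\Theta_3|\leq8M^{18}/\rho\leq n^{C+1}. \]
By the pigeonhole principle over dyadic scales, there is $t\in[1/M,1/20]$ with $|U(2t)|=O(|U(t)|)$. Since $U(t)+U(t)\subseteq U(2t)$, Theorem~\ref{thm:FR}(2) gives a progression $P\supseteq U(t)$ with the stated rank, volume and properness. Finally, $\E\,\psi(X_B)^2\leq M^{-4}$ by the definition of $\Theta_3$, so Markov's inequality gives $\PP(X_B\notin U(1/M))\leq M^{-2}$.
\end{proof}

To pass from values to entries we use L\'evy's reflection principle in the following form.

\begin{fact}\label{fact:levy}
Let $T_1,\dots,T_n$ be the partial sums of independent, symmetric, finitely supported random elements of an abelian group, and let $U$ be a subset of the group. Then
\[ \PP(2T_a\notin U+U\text{ for some }a)\leq2\,\PP(T_n\notin U). \]
\end{fact}

\begin{proof}
Negate all steps after the first $a$ with $2T_a\notin U+U$. This preserves the law of the walk. The old and new endpoints add up to $2T_a$, so they cannot both lie in $U$.
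\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entries}]
Let $P$ be given by Lemma~\ref{lem:values}, and let $r$ be its rank. Let $I'$ and $J'$ be the supports of the vectors $Y$ and $Z$ that define $X_B$. Each index independently lies in $I'$ with probability $p:=q\lambda_3/2=M^{-100}/2$, in $J'$ with probability $p$, and in neither otherwise. For $i\neq j$ define a weight $w(i,j)\in[0,1]$ by
\[ w(i,j):=\frac1{300(r+1)}\sum_{s=1}^r\frac{x_s(4B_{ji})^2}{h_s^2}\quad\text{if }4B_{ji}\in16P, \]
and $w(i,j):=1$ otherwise. We claim that
\begin{equation}\label{eq:light}
\PP\Big(\sum_{i\in I',\,j\in J'}w(i,j)\geq\frac12\Big)=o(1).
\end{equation}

With probability $1-o(1)$ we have $\PP(X_B\notin P\mid I',J')\leq10^{-3}$. Fix such supports, so that the non-zero coordinates of $Y$ and $Z$ are independent uniform signs. Put $T_{a,b}:=\sum_{i\leq a,\,j\leq b}B_{ji}Y_iZ_j$. Apply Fact~\ref{fact:levy} first in the variables $Z_j$, with $U=P$. Then apply it in the variables $Y_i$, to the vector-valued walk $a\mapsto(2T_{a,b})_{b\in[n]}$, with $U$ the Cartesian power of $2P$. We find that, with probability at least $1-4\cdot10^{-3}$,
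\begin{equation}\label{eq:partial}
4T_{a,b}\in4P\qquad\text{for all }a,b.
\end{equation}

On this event, $4B_{ji}Y_iZ_j=4(T_{i,j}-T_{i-1,j}-T_{i,j-1}+T_{i-1,j-1})$ lies in $16P$. In particular, $4B_{ji}\in16P$ for all $i\in I'$ and $j\in J'$. Since $P$ is $16$-proper, the same identity holds for the coordinates. Summing it over $i$ and $j$, we see that on the event \eqref{eq:partial},
\[ \Big|\sum_{i\in I',\,j\in J'}x_s(4B_{ji})Y_iZ_j\Big|=|x_s(4T_{n,n})|\leq4h_s . \]
The sum on the left is a real bilinear form in independent signs. If its variance is $\sigma^2>0$, then its fourth moment is at most $9\sigma^4$. By the Paley--Zygmund inequality, its square exceeds $\sigma^2/2$ with probability at least $1/36>4\cdot10^{-3}$. Hence $\sigma^2\leq32h_s^2$. Summing over $s$ proves \eqref{eq:light}.

Next we show that fewer than $1/p$ indices $i$ satisfy $\sum_jw(i,j)\geq10/p$. Otherwise, let $S_0$ consist of $1/p$ of them. With probability at least $1/2$, some $i\in S_0$ lies in $I'$. Given the placement of the indices in $S_0$, the sum $\sum_{j\in J'\setminus S_0}w(i,j)$ has mean at least $9$ and variance at most its mean. So it exceeds $1$ with probability at least $1/2$, contrary to \eqref{eq:light}. In the same way, fewer than $1/p$ indices $j$ satisfy $\sum_iw(i,j)\geq10/p$.

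Delete both sets of indices, and let $\Sigma$ be the total remaining weight. The sum in \eqref{eq:light}, restricted to the remaining indices, has mean $p^2\Sigma$. Two of its terms can be positively correlated only if they have the same $i$ or the same $j$. Its variance is therefore at most
\[ p^2\Sigma+2p^3\cdot(10/p)\,\Sigma=21p^2\Sigma . \]
By Chebyshev's inequality and \eqref{eq:light}, we must have $\Sigma<200/p^2$. Finally, delete one index from each of the at most $\Sigma$ remaining pairs with $4B_{ji}\notin16P$. The set $S$ of all deleted indices has the required properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Two tasks remain. We must control the rank of the progression, because Lemma~\ref{lem:entries} loses a power of $M$ in each dimension, and we must account for the linear terms of $Q$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $P$ and $S$ from Lemma~\ref{lem:entries}. If $h_s\leq n^{\eps/4}$, then only $O(M^{200}n^{\eps/2})$ pairs of distinct $i,j\notin S$ have $x_s(4B_{ij})\neq0$. Add the indices of these pairs to $S$, and discard all such dimensions $s$. Since $M^{200}=O(n^{\eps/5})$, we still have $|S|\leq n^{\eps}/2$. Each of the $r$ remaining dimensions has $h_s>n^{\eps/4}$, and $\prod_sh_s\leq M^{19}/\rho\leq n^{C+1}$. Hence $r\leq4(C+1)/\eps$.

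For each remaining $s$, define the integer form
\[ G_s(x):=\sum_{\substack{i,j\notin S\\ i\neq j}}x_s(4B_{ij})\,x_ix_j . \]
Then $\|G_s\|_2\leq M^{101}h_s$, and by the choice of $\mu$,
\begin{equation}\label{eq:product}
\prod_{s=1}^rM^{101}h_s\leq M^{101r+19}\rho^{-1}\leq n^{\eps}\rho^{-1}.
\end{equation}

Choose $z$ with $\PP(Q(\xi)=z)=\rho$, and fix the variables in $S$ so that the conditional probability of $Q=z$ is at least $\rho$. The quadratic part of $Q$ is $\frac12\la Ax,x\ra$, and $x_i^2=1$ on the cube. So Lemma~\ref{lem:subtract}(1) shows that, on our subcube,
\[ Q=\sum_tu_tw_t+\sum_{s=1}^r\frac{g_s}8G_s+\ell . \]
Here the first sum has $O(1)$ terms, the forms $\ell,u_t,w_t$ are affine, and the $u_t$ have integer coefficients of size $n^{O(1)}$.

The vector of all the values $u_t(\xi)$ and $G_s(\xi)$ has only $n^{O(1)}$ possibilities. So there are integers $c_t$ and $d_s$ for which the event
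\[ \{Q=z\}\cap\{u_t=c_t\text{ for all }t\}\cap\{G_s=d_s\text{ for all }s\} \]
has probability $n^{-O(1)}$. The affine form $\ell':=\ell+\sum_tc_tw_t$ is constant on this event. By Theorem~\ref{thm:NV}, all but at most $n^{\eps}/2$ of its coefficients lie in a progression of rank $O(1)$ and volume $n^{O(1)}$. Fix the exceptional variables as well, choosing their values so that the probability of $\{u_t=c_t\text{ for all }t\}$ does not decrease.

On the new subcube, $\ell'$ is a constant plus a complex combination of $O(1)$ integer linear forms with coefficients of size $n^{O(1)}$. Each $G_s$ becomes a multilinear quadratic form $G_s'$, with $\|G_s'\|_2\leq\|G_s\|_2$, plus a constant and one more such integer linear form. Thus
\[ Q=c'+\sum_t(u_t-c_t)w_t+\sum_j\gamma_ju_j'+\sum_{s=1}^r\frac{g_s}8G_s', \]
where $c',\gamma_j\in\CC$ and the $u_j'$ are $O(1)$ integer linear forms with coefficients of size $n^{O(1)}$. By the pigeonhole principle, there are integers $c_j'$ such that all the forms $u_t-c_t$ and $u_j'-c_j'$ vanish simultaneously with probability $n^{-O(1)}$.

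Replace each $u_j'$ by $u_j'-c_j'$, adjust the constant term, and regard $\gamma_j$ as a constant affine form. Discard any $G_s'$ which is zero. This gives the representation \eqref{eq:main}, and \eqref{eq:size} follows from \eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Take the representation \eqref{eq:main}, and suppose that it has $r_0$ forms $G_s$. Write $u_t(i)$ and $w_t(i)$ for the coefficients of $x_i$, taken to be zero if $x_i$ is fixed. The symmetric matrix $L_{ij}:=\sum_t(u_t(i)w_t(j)+u_t(j)w_t(i))$ has rank at most $2m$. Multilinear representations on the cube are unique. So if neither $x_i$ nor $x_j$ is fixed, then $a_{ij}-L_{ij}$ is the coefficient of $x_ix_j$ in $\sum_sg_sG_s$. This excludes at most $n^{1+\eps}$ pairs.

Let $h_s:=\lfloor\|G_s\|_2(r_0/k)^{1/2}\rfloor$. At most $k/r_0$ coefficients of $G_s$ exceed $h_s$ in absolute value. So, outside a further $k$ pairs, $a_{ij}-L_{ij}$ lies in the progression formed by those $g_s$ with $h_s\geq1$. If there are $r$ of these, its volume is $O(k^{-r/2}\prod_{s\leq r_0}\|G_s\|_2)$, because every $\|G_s\|_2$ is at least $1$. Now apply \eqref{eq:size}.
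\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Put $d:=\binom n2$ and $h:=\lfloor n^{C-1}/10\rfloor$. If all coefficients of $Q$ are integers in $[-h,h]$, then $\PP(|Q(\xi)|\leq2hn)\geq3/4$ by Chebyshev's inequality, and so $\rho(Q)\geq n^{-C}$. There are $(2h+1)^d$ such forms, which gives the lower bound.

For the upper bound, fix $\eps\in(0,1)$ and apply Theorem~\ref{thm:main}. There are $n^{o(d)}$ choices for the set of fixed variables, the coefficients of $Q$ which involve them, the forms $u_t$, and the integers $r$ and $R_s:=\lceil\|G_s\|_2\rceil$. A volume comparison shows that a ball of radius $R$ contains at most $(O(1+R/n))^d$ points of $\Z^d$. By \eqref{eq:size},
\[ \prod_s(1+R_s/n)=O\Big(\max\Big\{1,\ n^{-1}\prod_sR_s\Big\}\Big)=O(n^{C-1+\eps}). \]
So there are at most $n^{(C-1+\eps+o(1))d}$ choices for the forms $G_s$. Once these are chosen, the remaining coefficients of $Q$ depend linearly on the $w_t$ and $g_s$. They therefore lie in a subspace of dimension $O(n)$, which contains $n^{O(n)}$ integer points of the cube of side $2n^C$. Since $\eps$ is arbitrary, this gives the upper bound.

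If \eqref{eq:size} held with $n^{-\eta}$ in place of $n^{\eps}$, for some $\eta>0$, then the same count would give the exponent $\max\{0,C-1-\eta\}$ in place of $C-1$. This would contradict the lower bound.
\end{proof}

\end{document}
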